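# TAUT FOLIATIONS OF BOUNDED DEPTH IN 3-MANIFOLDS OF BOUNDED VOLUME

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gabai proved that an irreducible 3-manifold with positive first Betti number has a taut foliation of finite depth. We show that, for a hyperbolic manifold, the depth can be taken to be at most a universal constant times the volume. The proof uses Lackenby's method for bounding a sutured manifold hierarchy by means of a handle structure. We recast this method so that the bound is unaffected by Dehn filling, and so that the hierarchy can be spun into a foliation of comparable depth. As a consequence, the depth of any knot is bounded linearly by the twist number of any of its diagrams.

## 1. Introduction

We begin with a question about knots. Let $K$ be a knot in $S^3$ and let $S$ be a minimal genus Seifert surface. Gabai [5] proved that $S$ is a leaf of a taut foliation of the knot exterior with finite depth. Here, a compact leaf has *depth* zero, and a leaf has depth at most $k$ if all the other leaves in its closure have depth less than $k$. The depth of a foliation is the largest depth of a leaf, and the *depth of $K$* is the smallest depth of a taut foliation of its exterior. Throughout, foliations are $C^0$, transversely oriented, and meet the boundary tori transversely without Reeb annuli.

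Depth measures how far $K$ is from being fibred, and it can be arbitrarily large [3]. Must a hyperbolic knot of large depth have large volume? Our first theorem answers this question.

**Theorem 1.1.** *There is a universal constant $C$ such that every hyperbolic knot $K$ satisfies $\mathrm{depth}(K)\le C\,\mathrm{vol}(S^3-K)$.*

This is a case of a result about general 3-manifolds. Let $M$ be a compact connected oriented irreducible 3-manifold whose boundary is a (possibly empty) union of tori.

**Definition 1.2.** A *starting surface* in $M$ is a non-empty oriented properly embedded surface that is incompressible and norm-minimising, has no null-homologous union of components, and meets each component of $\partial M$ in a non-empty family of coherently oriented essential curves.

Starting surfaces exist whenever $b_1(M)>0$.

**Theorem 1.3.** *There is a universal constant $C$ with the following property. If the interior of $M$ is hyperbolic with finite volume, then every starting surface is a union of leaves of a taut foliation with depth at most $C\,\mathrm{vol}(M)$.*

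Geometry enters only through the theorem of Jørgensen and Thurston, which presents $M$ as a Dehn filling of a manifold with a small triangulation. The main result is topological.

**Theorem 1.4.** *Suppose that every embedded torus in $M$ separates, and that the exterior of some (possibly empty) link in $M$ has an ideal triangulation with $t$ tetrahedra. Let $S$ be a starting surface. Then $M$ cut along $S$ can be reduced to a product sutured manifold by at most $10^7t$ taut decompositions. Moreover, $S$ is a union of leaves of a taut foliation of $M$ with depth at most $10^7t$.*

The point is that the filling slopes do not appear in the bound. The following consequence requires no hyperbolicity.

**Corollary 1.5.** *The depth of a knot is at most a universal constant times the number of twist regions in any of its diagrams.*

The length of sutured manifold hierarchies has been bounded before. Lackenby's work on exceptional surgery curves [11] yields a bound that is linear in the number of tetrahedra of $M$ itself. This is developed in [12], and for Haken hierarchies in [13]. Juhász [9] bounded the length by twice the logarithm of the rank of sutured Floer homology. Both quantities are unbounded on the twist knots, which have bounded volume. In addition, these hierarchies use annuli to which Gabai's finite depth construction does not directly apply. Volume has been related to the guts of the first surface [1, 2], and hyperbolic geometry to the junctures of a finite depth foliation [8]. As far as we know, no upper bound on depth or hierarchy length by any function of volume was available.

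The main idea is taken from [11]. A decomposing surface cuts a handle structure into very many pieces, but almost all of them have index zero and fit together into $I$-bundles. Once these are set aside, the complexity of what remains goes down.

We add two things. First, we allow a handle structure to contain solid tori attached along arbitrary slopes. Each is charged only for its contact with the 1-handles, and it turns into 2-handles at no extra cost when a surface first cuts it. Second, we show that the modifications needed to control complexity are compatible with the conditions needed to build a foliation.

The index, and the use of tubing to control it, are due to Scharlemann [14]. The simplifications in Section 6 follow Sections 7 and 8 of [11]. The counting in Section 7 resembles the tower arguments of Howie [7] and the accessibility argument of Delzant and Potyagailo [4]. The spinning in Section 8 is Gabai's [5].

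## 2. Sutured manifolds and their height

We use the conventions of [14], as summarised in Section 3 of [11]. A *sutured manifold* $(N,\gamma)$ is a compact oriented 3-manifold whose boundary is divided by curves $\gamma$ into surfaces $R_-$ and $R_+$. These are normally oriented inwards and outwards respectively. We write $R$ or $R(N)$ for their disjoint union.

The manifold is *taut* if it is irreducible and both $R_\pm$ are incompressible and norm-minimising in $H_2(N,\gamma)$. It is a *product* if it has the form $(F\times I,\partial F\times\{1/2\})$. Decomposing along an oriented surface $S$ transverse to $\gamma$ gives a sutured manifold $N_S$. The decomposition is *taut* if $N$ and $N_S$ are. We identify $H_2(N,\partial N)$ with $H^1(N)$.

We need three standard facts.

**(2.1)** If $N$ is taut, every non-zero class in $H^1(N)$ is represented by a surface $S$ such that $N_S$ is taut and no curve of $\partial S$ bounds a disc in $R$. Any surface with these two properties is incompressible. (See [14, Theorem 2.6] and [11, Section 3].)

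**(2.2)** Suppose that no curve of $\partial S$ bounds a disc in $R$, and that no component of $S$ is a disc disjoint from $\gamma$. If $N_S$ is taut, then so is $N$ [14, Theorem 3.6].

**(2.3)** A *product disc* is a disc meeting $\gamma$ twice. A *product annulus* has one boundary curve in each of $R_\pm$. If $S$ is a product disc or an incompressible product annulus, then $N$ is taut if and only if $N_S$ is [14, Lemma 4.2].

Two sutured manifolds are *equivalent* if they are related by product disc decompositions, the deletion of product components, and the inverses of these operations. Being taut and being a product are both invariant under equivalence.

We call $N$ *admissible* if it is taut, it has no closed components, every torus in it separates its component, and no component of $R$ is a sphere or a torus.

When we decompose along $S$, a suture forms on exactly one side of each arc or curve of $\partial S\cap R$. We call the other side the *smooth side*.

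**Definition 2.4.** A *trap* for $S$ is a compact connected surface $W$ in the interior of $R$ such that $\emptyset\ne\partial W\subset\partial S$ and $W$ lies on the smooth side of each of its boundary curves. The interior of $W$ may meet $\partial S$.

The surface $S$ is *conditioned* if it has no trap, no component of $S$ is a sphere or a torus, and no curve of $\partial S$ bounds a disc in $R$.

The *height* $h(N)$ is the least number of taut decompositions along conditioned surfaces, possibly disconnected, that take $N$ to a product.

This is a variant of Scharlemann's notion of a conditioned surface. If $S$ has no trap, each closed component of $R(N_S)$ is a copy of a closed component of $S$ or of $R(N)$. Hence, taut decompositions along conditioned surfaces preserve admissibility.

**Definition 2.5.** Thicken the sutures of $N$ to annuli $\gamma\times I$. Let $P$ be an oriented surface, possibly disconnected or non-compact. Identify a compact 1-submanifold $\sigma$ of $\partial P$ with a 1-submanifold of $\gamma$. Gluing $P\times I$ to $N$ along $\sigma\times I$, compatibly with orientations, gives an *extension* of $N$.

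We call $\partial P-\sigma$ the *free boundary* of $P$. A component of $P$ is *enclosed* if it is compact and its boundary is non-empty and lies in $\sigma$. The extension is *free* if no component is enclosed.

A compact free extension of $N$ is equivalent to $N$. Indeed, arcs with endpoints on the free boundary cut $P$ into discs, closed surfaces and collars of components of $\sigma$. These arcs give product discs.

## 3. Diagrams and their complexity

**Definition 3.1.** A *diagram* $\Delta$ for $(N,\gamma)$ consists of:

- a union $\Lambda$ of disjoint solid tori in the interior of $N$;
- a description of the closure of $N-\Lambda$ as a disjoint union of handlebodies $H$ with 2-handles attached, where $\gamma\subset\partial H$;
- disjoint discs in $H$, called *faces*, that cut $H$ into *balls*.

The boundary of each face is transverse to $\gamma$. It crosses the attaching annuli of the 2-handles in spanning arcs, called *marks*. The rest of it consists of *sides*, and a side lying in $\partial\Lambda$ is a *torus side*. We require that any face with a torus side has at least two marks.

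For a face $V$, let $a(V)$ be its total number of marks and torus sides. Its *index* is
$$I(V)=a(V)+|\partial V\cap\gamma|-2 .$$
We call $V$ *positive* if $I(V)>0$. A face with a torus side is always positive. For a positive face, set
$$\psi(V)=7^{a(V)}\,(2I(V)-1).$$

Let $\Gamma(\Delta)\subset H$ be the graph with an edge dual to each positive face and a vertex in each ball that meets a positive face. If it has $v(\Delta)$ vertices, the *complexity* of $\Delta$ is
$$c(\Delta)=3\sum_{V\text{ positive}}\psi(V)-v(\Delta).$$

Each face meets at most two balls, so $c(\Delta)\ge0$. For the same reason, deleting faces or lowering their values of $\psi$ cannot increase $c$, and it strictly decreases $c$ if the sum of the $\psi(V)$ drops. The meridians of $\Lambda$ play no part in $c$.

**Lemma 3.2.** *Let $V$ be a positive face and let $0\le k\le a(V)$. Let $V_1,\dots,V_p$ be positive faces with $a(V_j)\le a(V)-k$ for each $j$ and $\sum I(V_j)\le I(V)+k$. Then*
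$$\sum\psi(V_j)\le\psi(V)-4k.$$
*When $k=0$, equality forces $p=1$.*

*Proof.* Write $a=a(V)$ and $I=I(V)$. The case $p=0$ is clear. Otherwise, the sum is at most $7^{a-k}(2I+2k-p)$, which settles the case $k=0$. For $k\ge1$, this is at most
$$7^{a-k}(2k+1)(2I-1)\le\tfrac37\psi(V).$$
Finally, $\tfrac47\psi(V)\ge4\cdot7^{k-1}\ge4k$. $\square$

A *loop face* of a 2-handle $e$ is a face of index zero with two marks, both belonging to $e$. Suppose that $e$ has $r\ge1$ loop faces. The union of $e$ and the 1-handles dual to these faces is an $I$-bundle $J(e)$ over a connected surface of Euler characteristic $1-r$. Its horizontal boundary lies in $R$, and its vertical boundary consists of properly embedded annuli. These bundles correspond to the amalgams of [11].

**Definition 3.3.** A diagram is *reduced* if every face is positive or a loop face, and the vertical boundary of every bundle $J(e)$ is incompressible in $N$.

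## 4. The structure of the proof

We now state five propositions and deduce the main theorems from them.

**Proposition 4.1.**

*(i) Equivalent taut sutured manifolds have the same height.*

*(ii) If $N$ is admissible, every non-zero class in $H^1(N)$ is represented by a conditioned surface $S$ with $N_S$ taut.*

*(iii) Let $N$ be admissible, and let $A$ be an oriented properly embedded annulus disjoint from $\gamma$ with $[A]\neq0$. Then $N_A$ is admissible and $h(N)\le h(N_A)+2$.*

**Proposition 4.2.** *An admissible sutured manifold with a diagram $\Delta$ is equ	ivalent to an admissible one, possibly empty, that has no product components and has a reduced diagram of complexity at most $c(\Delta)$.*

**Proposition 4.3.** *Let $N$ have a reduced diagram $\Delta$, and let $N\to N_S$ be a taut decomposition along a conditioned surface. Then there is a surface $S'$ in $N$ such that $N_{S'}$ is a compact free extension of $N_S$ and has a diagram $\Delta'$ with $c(\Delta')\le c(\Delta)$. The inequality is strict if $[S]$ is non-zero on $\Gamma(\Delta)$.*

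**Proposition 4.4.** *Let $N$ be non-empty and admissible, with no product components and with a reduced diagram $\Delta$. Suppose that every class in $H^1(N)$ vanishes on $\Gamma(\Delta)$. Then there is an annulus $A$ as in Proposition 4.1(iii) such that $N_A$ is equivalent to an admissible manifold with a diagram of complexity less than $c(\Delta)$.*

**Proposition 4.5.** *Let $M$ and $S$ be as in Theorem 1.4, and suppose that $M$ is not a solid torus. Then $S$ is a union of leaves of a taut foliation with depth at most $h(M_S)$.*

*Proof of Theorem 1.4.* We claim that $h(N)\le2c(\Delta)$ for every admissible $N$ with a diagram $\Delta$. We induct on $c(\Delta)$. By Propositions 4.2 and 4.1(i), we may assume that $\Delta$ is reduced, and that $N$ is non-empty with no product components.

Suppose that some class is non-zero on $\Gamma(\Delta)$. Apply Proposition 4.1(ii) to this class, and then Proposition 4.3. The manifold $N_{S'}$ is admissible, and
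$$h(N)\le h(N_S)+1=h(N_{S'})+1\le2(c(\Delta)-1)+1 .$$
If there is no such class, Propositions 4.4 and 4.1 give
$$h(N)\le h(N_A)+2\le2(c(\Delta)-1)+2 .$$
This proves the claim.

We may assume that $M$ is not a solid torus. Then $M$ is a taut sutured manifold with $R_-=\partial M$, and its decomposition along $S$ is taut. The surface $S$ is conditioned: its boundary is coherently oriented, and a torus component would be null-homologous. So $M_S$ is admissible.

Let $\Lambda$ be a neighbourhood of the given link, and take the handle structure dual to the ideal triangulation of its exterior. This is a diagram for $M$ with $2t$ faces. Each face has three marks and at most three torus sides, so all faces are positive and the diagram is reduced. Its complexity is at most $6\cdot7^7t$. Proposition 4.3 and the claim now give
$$h(M_S)\le12\cdot7^7t<10^7t .$$
Proposition 4.5 supplies the foliation. $\square$

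*Proof of Theorems 1.3 and 1.1.* Every torus in a hyperbolic manifold is compressible or peripheral, and so separates. By the theorem of Jørgensen and Thurston (see [10]), $M$ contains a link whose exterior has a triangulation with $O(\mathrm{vol}(M))$ tetrahedra. Adding a small unknot, we may assume that this exterior has boundary.

Cone off the boundary components. Then remove the finite vertices, which costs two extra tetrahedra for each vertex [15]. Since volumes are bounded below, we obtain an ideal triangulation with $O(\mathrm{vol}(M))$ tetrahedra, and Theorem 1.4 applies. For Theorem 1.1, note that a minimal genus Seifert surface is a starting surface. $\square$

*Proof of Corollary 1.5.* Suppose that the diagram has $w\ge1$ twist regions. Encircle each of them by an unknot, and remove all full twists. This gives a connected link diagram with at most $5w$ crossings, and the knot exterior is a Dehn filling of the exterior of this link. The link exterior has an ideal triangulation with $O(w)$ tetrahedra [15]. Since every torus in $S^3$ separates, Theorem 1.4 applies. $\square$

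## 5. Advancing a decomposing surface

**Definition 5.1.** Let $W$ be a compact surface in the interior of $R$. Suppose that $W\cap\partial S$ is a 1-manifold in $\partial W$ that meets every component of $W$, and that $W$ lies on its smooth side. We *advance $S$ over $W$* by forming $S\cup W$ and pushing it slightly into $N$ so that it becomes properly embedded.

An *enlargement* of $S$ is any surface obtained from $S$ by advances and by ambient isotopies that preserve $\gamma$.

An advance preserves $[S]$ and $\partial S\cap\gamma$. It replaces $N_S$ by its extension by $W\times I$, which is the thin region between $W$ and its pushed-in copy.

An arc in $R$ is a *tubing arc* if it meets $\partial S$ precisely in its endpoints and lies on the smooth side at both. Advancing over a neighbourhood of such an arc is called *tubing*.

**Lemma 5.2.** *If $S$ has a trap, then some advance supported in that trap deletes at least one closed curve of $\partial S$, and changes the other curves only by a small isotopy.*

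*Proof.* Pass to a trap $W$ that is minimal under inclusion. Along the non-smooth side of each curve of $\partial S$ in the interior of $W$, remove a thin annulus. Call the result $W'$.

Every component of $W'$ meets $\partial S$. Otherwise, some region of $W-\partial S$ would lie on the non-smooth side of all its boundary curves, and a component of its complement in $W$ would be a smaller trap. So we may advance over $W'$. $\square$

**Lemma 5.3.** *Let $S$ be conditioned, and let $S'$ be an enlargement of $S$. Then $N_{S'}$ is a compact free extension of $N_S$, and each closed component of $S'$ is isotopic to a component of $S$.*

*Proof.* Carry $S$ along with the ambient isotopies. The surfaces over which we advance then fit together to form a surface $P$. We have $S'=S\cup P$, and $N_{S'}$ is the extension of $N_S$ by $P\times I$. There is an orientation-preserving immersion of $P$ into the interior of $R$. It embeds $P\cap\partial S$ and places $P$ on the smooth side of it.

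Suppose that some component of $P$ is enclosed. Count the preimages in this component of each point of $R$. This function vanishes near $\gamma$. It jumps only across certain closed curves of $\partial S$, where it increases by one towards the smooth side. In the component of $R$ containing these curves, a component of the set where the function is greatest is a trap. This is a contradiction.

Finally, a new closed component of $S'$ would contain an enclosed component of $P$. $\square$

An enlargement may be compressible. The following lemma is a substitute for incompressibility (compare [11, Lemma 9.9]).

**Lemma 5.4.** *Let $N\to N_S$ be a taut decomposition along a conditioned surface, and let $S'$ be an enlargement of $S$. Let $D$ be a disc in the interior of $N$ with $D\cap S'=\partial D$. Then $\partial D$ cuts off a planar subsurface $Q$ of $S'$ such that $(S'-Q)\cup D$ is an enlargement of $S$.*

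*Proof.* Each component of $S$ either meets $\gamma$ or has non-trivial image in $\pi_1(N)$. This follows from (2.1) and the incompressibility of $R$. Hence the same is true of each component of $S'$.

By Lemma 5.3, $N_{S'}$ is taut, so $\partial D$ bounds a disc $E$ in $R(N_{S'})$. By the first paragraph, $E$ contains no whole component of $S'$. So $E$ is the union of a planar subsurface $Q$ of $S'$ and some discs in $R(N)$.

Advance over these discs, so that $E$ lies in the surface. The sphere $D\cup E$ bounds a ball. The interior of this ball misses the surface, again by the first paragraph. Isotope $E$ across it to $D$. $\square$

*Proof of Proposition 4.1(ii).* Start with a surface provided by (2.1), and apply Lemma 5.2 until no trap remains. Each step extends the decomposed manifold along whole sutures that are non-trivial in $\pi_1(N)$. So tautness is preserved, by (2.3).

Irreducibility rules out sphere components. Torus components separate, so they can be deleted without changing the class. This preserves tautness, by (2.2). $\square$

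*Proof of Proposition 4.1(i).* We show by induction on $n$ that the property $h\le n$ is invariant under equivalence. The case $n=0$ is clear, and so is the addition or deletion of product components. Let $N\to N_S$ be a taut decomposition along a conditioned surface, with $h(N_S)\le n-1$.

The inverse of a product disc decomposition attaches a 1-handle along two small arcs of $\gamma$. We may choose these arcs to miss $\partial S$. Then $S$ is conditioned in the new manifold, and decomposing along it gives $N_S$ with the 1-handle attached. The inductive hypothesis applies.

Now let $D$ be a product disc in $N$. Among the enlargements of $S$ that are transverse to $D$, choose $S'$ to minimise, in this order:

- the number of arcs of $S'\cap D$;
- the number of closed curves of $S'\cap D$;
- the number of components of $\partial S'$.

By Lemma 5.4, $S'\cap D$ has no closed curves. Also, $\partial D$ contains no tubing arc, since tubing along it would remove an arc of $S'\cap D$. By Lemma 5.2, no trap is disjoint from $\partial D$.

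If $S'\cap D$ has $m$ arcs, then $D$ is cut into $m+1$ discs, which meet the sutures of $N_{S'}$ in $2m+2$ points in total. Each disc meets them an even number of times. This number is non-zero, because there is no tubing arc. So these are all product discs.

Let $S_1\subset N_D$ be $S'$ cut along $D$. Then $(N_D)_{S_1}$ is obtained from $N_{S'}$ by decomposing along these product discs. By Lemma 5.3, it is equivalent to $N_S$. By the same lemma, $S_1$ has no sphere or torus components.

We claim that $S_1$ has no trap. Suppose that $W$ is a trap, say in $R_+(N_D)$. Let $D_+$ be the copy of $D$ in $R_+(N_D)$. Its edge $\partial D\cap R_-$ is part of a suture. Each arc of $\partial W\cap D_+$ has both endpoints on the other edge.

The smooth side of such an arc faces the suture. Otherwise, the smooth sides at its two endpoints would face each other along $\partial D\cap R_+$. The same would then hold for two adjacent points of $\partial S'$, which would give a tubing arc.

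It follows that if $W$ meets $D_+$, then it reaches the suture, which is impossible. So $W$ is a trap for $S'$ that is disjoint from $\partial D$. This contradiction proves the claim.

Finally, suppose that some curve of $\partial S_1$ bounds a disc in $R(N_D)$, and take an innermost such disc. It is not a trap, so it is a component of $R((N_D)_{S_1})$. By tautness, it lies on a ball with a single suture. Since there are no traps, the opposite disc of this ball is a component of $S_1$. Deleting this component from $S_1$ simply deletes the ball.

After finitely many such deletions, $S_1$ is conditioned. Hence $h(N_D)\le n$. $\square$

*Proof of Proposition 4.1(iii).* The annulus $A$ is incompressible, since discs with boundary in $R$ are null-homologous. Also, $\partial A$ does not bound an annular trap. For the union of such a trap with $A$ would give a non-separating torus.

If $A$ is a product annulus, then $N_A$ is admissible by (2.3). So suppose that $\partial A\subset R_+$, the other case being symmetric. Then $N_A$ is irreducible, and $R_-(N_A)$ is the union of $R_-$ and a copy of $A$. The values of $\chi_-(R_\pm)$ are unchanged, and they are equal.

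Take any surface in $N_A$ that has the same boundary and relative class as $R_\pm(N_A)$. Join its two boundary curves along the new sutures by a copy of $A$. Since these curves are non-trivial in $\pi_1(N)$, this does not change $\chi_-$. The result is homologous to $R_-$ in $H_2(N,\gamma)$. Hence $R_\pm(N_A)$ are norm-minimising.

Only their annulus and torus components could therefore be compressible. The annuli have non-trivial cores. There are no tori or spheres, by the first paragraph. So $N_A$ is admissible.

Now apply Lemma 5.2 to $A$, at most twice, to obtain a surface $S$ with no trap. Then $N_S$ is an extension of $N_A$ by some $P\times I$. An enclosed component of $P$ contains a trap with at most two boundary curves. This trap is neither a disc nor an annulus, so it has positive genus. In particular, $S$ is conditioned.

Choose a non-separating curve in each enclosed component of $P$. The vertical annuli over these curves form a conditioned surface in $N_S$, since each of their boundary curves has a dual curve disjoint from the others. Decomposing along them gives a compact free extension of $N_A$. So $N_S$ is taut by (2.2), and $h(N)\le h(N_A)+2$ by (i). $\square$

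## 6. Reducing a diagram

*Proof of Proposition 4.2.* We delete product components whenever they appear, and apply the following procedures for as long as possible. Each preserves admissibility and the equivalence class, reduces the number of faces, and does not increase complexity.

Recall that a non-positive face has no torus side. So the 2-handles that it meets have both horizontal discs in $\partial N$. Removing these 2-handles does not affect the requirement on torus sides in Definition 3.1.

**Procedure 1.** *A face with no marks and no sutures.*

This face is a disc with boundary in $R$. By tautness, it cuts off a ball disjoint from $\gamma$. Delete this ball, with all the handles and solid tori that it contains.

**Procedure 2.** *A face with one mark and no sutures.*

Cancel the 1-handle dual to this face against the 2-handle. The other marks of this 2-handle disappear.

**Procedure 3.** *A face with one mark and one suture.*

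Cancel in the same way, and reroute the suture along the rest of the attaching curve. The other marks of the 2-handle become points of $\gamma$.

**Procedure 4.** *A face with no marks and two sutures.*

This face is a product disc. Decompose along it.

**Procedure 5.** *A face of index zero with marks from two different 2-handles.*

Merge its 1-handle and these two 2-handles into a single 2-handle.

A face cannot have no marks and exactly one suture, because $\gamma$ separates $R_-$ from $R_+$. So when none of these procedures applies, every non-positive face is a loop face.

**Procedure 6.** *A bundle $J=J(e)$ with a compressible vertical annulus.*

Some boundary curve of the horizontal boundary of $J$ bounds a disc in $R$. Let $E_1$ be an innermost such disc. The base of $J$ is not a disc, so the interior of $E_1$ misses $J$. Let $A$ be the vertical annulus containing $\partial E_1$. Its other boundary curve bounds a disc $E_2$ in $R$, which either contains $E_1$ or is disjoint from it.

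Suppose that $E_1\subset E_2$. The disc $E_1\cup A$ is parallel to $E_2$. So $A\cup(E_2-E_1)$ bounds a region that contains $J$, misses $\gamma$, and is a union of handles and solid tori. Deleting this region does not change the sutured manifold.

Suppose that $E_1$ and $E_2$ are disjoint. Then $E_1\cup A\cup E_2$ bounds a ball that meets $J$ only in $A$. Delete the handles and solid tori in this ball, and extend the $I$-bundle over it.

If the enlarged base has boundary, cut it into a disc along arcs. This presents the bundle as one 2-handle with fewer loop faces.

If the enlarged base is closed, the bundle is a component of $N$. Its boundary cannot lie entirely in $R_+$ or entirely in $R_-$, since tautness would then force it to consist of spheres and tori. So this component is a product, and we delete it.

When no procedure applies, the diagram is reduced. $\square$

**Lemma 6.1.** *Let $e$ be a 2-handle with $r\ge1$ loop faces, in a reduced diagram of a taut sutured manifold. Then $e$ has a mark on some positive face. If the horizontal boundary of $J(e)$ lies entirely in $R_+$ or entirely in $R_-$, then $r=1$.*

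*Proof.* If $e$ had no mark on a positive face, each vertical annulus of $J(e)$ would lie in the boundary of a ball. It would then be compressible.

Now suppose that the horizontal boundary $F$ of $J(e)$ lies in $R_+$. Replace $F$ in $R_+$ by the vertical boundary of $J(e)$. The resulting surface is homologous to $R_+$. Since the curves of $\partial F$ are non-trivial in $\pi_1(N)$, no discs or spheres are created. So $\chi_-$ changes by $\chi(F)=2(1-r)$, and tautness forces $r=1$. $\square$

## 7. The effect of a decomposition on complexity

*Proof of Proposition 4.3.* The proof has four steps.

**Step 1.** *Choosing the surface.*

Any surface can be isotoped, preserving $\gamma$, so that it meets $\Lambda$ in meridian discs, meets the 2-handles in copies of their cores, and is transverse to the faces. Among the enlargements of $S$ in this position, choose $S'$ to minimise the following quantities, in order:

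1. the number of meridian discs in $\Lambda$;
2. the number of discs in the 2-handles;
3. the number of arcs in the faces;
4. the number of closed curves in the faces;
5. the number of components of $\partial S'$.

By Lemma 5.3, $N_{S'}$ is a compact free extension of $N_S$.

The surface $S'$ meets each ball in discs. Otherwise, its intersection with some ball has a compressing disc in that ball. Apply Lemma 5.4 to this disc. The subsurface $Q$ either leaves the ball or contains a component of $\partial S'$. So removing it lowers one of the five quantities and raises none.

Since $S'$ has no sphere components, it follows that $S'$ meets the faces only in arcs.

**Step 2.** *The pieces of negative index.*

The arcs of $S'$ cut the faces into *pieces*. Define $a$ and $I$ for a piece as for a face. That is, count the sub-arcs of marks and of torus sides in its boundary, and its intersections with the sutures of $N_{S'}$.

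Each endpoint of an arc either divides a mark, divides a torus side, or creates one point on a suture. Hence, the index of a face is the sum of the indices of its pieces.

*Claim.* A piece of negative index has index $-1$, and its boundary contains an entire mark.

Let $E$ be such a piece. By parity, it misses the sutures, and $a(E)\le1$. No arc of $\partial E\cap\partial N$ has both endpoints on $S'$. For this would be a tubing arc, and tubing along it would lower (3). Since all faces have non-negative index, $E$ is not a whole face.

It follows that $a(E)=1$, and that $\partial E$ contains exactly one arc $\beta$ of $S'$. If the claim fails, we are in one of the following cases.

*Case A. Both ends of $\beta$ lie on one mark.*

Isotope $S'$ across $E$ and the adjacent part of the 2-handle. This removes two discs from the 2-handle, lowering (2).

*Case B. One end of $\beta$ lies on a mark, and the other lies on $\partial N$.*

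Isotope $S'$ across $E$ and the adjacent outermost part of the 2-handle. This isotopy is supported away from $\gamma$, and it lowers (2) by one.

*Case C. Both ends of $\beta$ lie on one torus side.*

If the ends lie on different meridian discs, isotope $S'$ across $E$ and the part of $\Lambda$ between these discs. This lowers (1).

Otherwise, the arc $E\cap\partial\Lambda$ leaves and returns to one meridian on the same side. So it cuts off a disc $E'$ from $\partial\Lambda-S'$. Apply Lemma 5.4 to the disc $E\cup E'$. If $Q$ contains the meridian disc, push $E'$ out of $\Lambda$, which lowers (1). If not, push $E'$ into $\Lambda$ and push $E$ off the face. This lowers (3), without raising (1) or (2).

Each case contradicts the choice of $S'$, and so the claim is proved.

By considering innermost arcs in Cases A and C, we also obtain the following.

(∗) *Each piece contains at most one sub-arc of any given mark or torus side.*

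**Step 3.** *The new diagram.*

Cutting $H$ and the 2-handles along $S'$ gives handlebodies with 2-handles attached. The pieces cut these handlebodies into balls.

Call a 2-handle of $\Delta$ *cancelled* if one of its marks lies in a piece of negative index. By the claim, such a 2-handle is disjoint from $S'$. For each cancelled 2-handle, choose one such piece and perform Procedure 2. The horizontal discs of a cancelled 2-handle lie both in $R_+(N)$ or both in $R_-(N)$, because the piece misses the sutures and the torus sides.

A solid torus of $\Lambda$ that misses $S'$ is kept. Each of its torus sides lies in a piece together with the two marks that flank it.

A solid torus that meets $S'$ is cut into copies of $D^2\times I$, each attached along an annulus. We regard each copy as a 2-handle attached along a core curve of its annulus. We choose this curve to avoid the other 2-handles and to cross each sub-arc of a torus side at most once.

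To see that this is possible, take a core curve with the fewest crossings. Two consecutive crossings along one sub-arc would be in opposite directions. Surgery along the interval between them would then give a core curve with fewer crossings.

Thus each sub-arc of a torus side of this solid torus is replaced by at most one mark. This does not increase $a$ or $I$ for any piece. We have now constructed a diagram $\Delta'$ for $N_{S'}$.

**Step 4.** *Counting.*

Let $V$ be a positive face of $\Delta$, and let $k(V)$ be the number of its marks that belong to cancelled 2-handles. By the claim, $V$ has at most $k(V)$ pieces of negative index. So the positive faces of $\Delta'$ lying in $V$ have total index at most $I(V)+k(V)$. By (∗), each has $a\le a(V)-k(V)$. By Lemma 3.2, their values of $\psi$ sum to at most $\psi(V)-4k(V)$.

Now let $V$ be a loop face of a 2-handle $e$. It contains a positive face of $\Delta'$ only if it has a piece of negative index, in which case $e$ is cancelled. Then the faces of $\Delta'$ lying in $V$ have no marks, and the positive ones have total index at most $2$. So their values of $\psi$ sum to at most $3$.

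By Lemma 6.1, $V$ is the only loop face of $e$, and $e$ has a mark on some positive face. Charge the contribution of $V$ to this mark.

In total, each positive face $V$ of $\Delta$ now accounts for at most $\psi(V)-k(V)$. Say that $V$ *drops* if it accounts for less than $\psi(V)$.

A face that does not drop has $k(V)=0$. By Lemma 3.2, it contains exactly one positive face of $\Delta'$. So any ball adjacent to it contains a vertex of $\Gamma(\Delta')$. If $d$ faces drop, then $v(\Delta')\ge v(\Delta)-2d$, and therefore
$$c(\Delta')\le c(\Delta)-d .$$

Suppose that $c(\Delta')=c(\Delta)$. Then no face drops, and so no 2-handle is cancelled. Also, $v(\Delta')=v(\Delta)$. Hence the natural map $\Gamma(\Delta')\to\Gamma(\Delta)$ is bijective on edges and on vertices. This map is homotopic in $N$ to the inclusion, and $\Gamma(\Delta')$ is disjoint from $S'$. So $[S]=[S']$ vanishes on $\Gamma(\Delta)$. $\square$

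*Proof of Proposition 4.4.* Each component of $N$ is irreducible, has boundary, and is not a ball. So there is a non-zero class $\phi\in H^1(N)$.

Its restriction to $H$ is dual to an integer combination $\sum n_VV$ of oriented faces. Since $\phi$ vanishes on $\Gamma(\Delta)$, we may alter this combination by a coboundary so that only loop faces appear.

A loop face $V$ of $e$ extends across $e$ to a vertical annulus or Möbius band $A_V$ in $J(e)$. If $A_V$ is a Möbius band, then the horizontal boundary of $J(e)$ is connected. So $V$ is the only loop face of $e$, by Lemma 6.1. Evaluating $\phi$ on the attaching curve of $e$ then gives $2n_V=0$.

Since $H_1(H)\to H_1(N)$ is onto, we deduce that $\phi=\sum n_V[A_V]$, where the sum is over annuli. So $[A]\neq0$ for some vertical annulus $A$ in some bundle $J=J(e)$.

Suppose first that the horizontal boundary of $J$ meets both $R_-$ and $R_+$. Remove $J$ from $N$, and place one suture in each vertical annulus. Then $N_A$ is a compact free extension of the result. In the new diagram, each remaining mark of $e$ has become one point of the sutures.

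Otherwise, Lemma 6.1 shows that the base of $J$ is an annulus. Then $N_A$ is obtained by removing $J$ and placing two sutures in one of its vertical annuli. Each remaining mark of $e$ has become at most two points of the sutures.

In both cases, Lemma 3.2 shows that $\psi$ drops on each positive face that has a mark of $e$. By Lemma 6.1, there is such a face. So the complexity decreases. $\square$

## 8. Constructing the foliation

Spinning a surface leaves a non-compact complement. We therefore work with all free extensions at once.

**Lemma 8.1.** *Suppose that $n$ taut decompositions along conditioned surfaces take $N$ to a product. Let $U=N\cup(P\times I)$ be a free extension. Then $U$ has a transversely oriented foliation, and closed saturated sets*
$$\emptyset=Z_{-1}\subset Z_0\subset\dots\subset Z_n=U,$$
*with the following properties.*

*(i) The surface $R(U)$, with its normal orientation, is a union of leaves lying in $Z_0$.*

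*(ii) The foliation is transverse to the $I$-fibres over $P$ and over the sutures of $U$.*

*(iii) Each leaf in $Z_i-Z_{i-1}$ is a closed subset of $U-Z_{i-1}$.*

*(iv) A leaf that is a closed surface is homeomorphic to a component of $R(U)$ or of one of the decomposing surfaces.*

*Proof.* If $n=0$, then $U$ is a product and we take the product foliation. So let $n\ge1$, and let $S$ be the first surface.

We may assume that $S$ meets $\gamma\times I$ in fibres. Finitely many of these lie over points of $\sigma$. Since the extension is free, there are disjoint proper arcs in $P$ running from these points to the free boundary or to infinity. Extend $S$ by the vertical rectangles over these arcs, giving a surface $\widehat S$ in $U$. Let $P_1$ be $P$ cut along the arcs. Each component of $P_1$ is closed, is non-compact, or has free boundary.

Attach a collar $R(U)\times[0,\infty)$ to $U$, forming $\widehat U$, and extend $\widehat S$ vertically through this collar. Let $L$ be the oriented double curve sum of the extended surface with all the levels $R(U)\times\{j\}$, for $j=0,1,2,\dots$. Let $U'$ be $\widehat U$ cut along $L$.

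Then $U'$ is assembled from $U_{\widehat S}$ and the products $W\times[j,j+1]$, where $W$ ranges over the components of $R(U)$ cut along $\partial\widehat S$. Where $W$ lies on the smooth side of $\partial\widehat S$, this product is attached to the previous layer (or to $U_{\widehat S}$, if $j=0$). Where $W$ lies on the other side, it is attached to the next layer. All these attachments are along sutures. So $U'$ is an extension of $N_S$.

We claim that this extension is free. An enclosed component cannot consist only of parts of $P_1$. So it has an outermost piece $W\times[j,j+1]$. This $W$ is compact, has non-empty boundary, misses the sutures of $U$, and lies on the smooth side of all its boundary curves. By the description of $P_1$, it lies in $R(N)$. It is therefore a trap for $S$, which is a contradiction.

The same argument shows that each closed component of $L$ is a component of $S$ or a copy of a closed component of $R(U)$.

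Tilt the vertical parts of $L$ slightly, in the direction given by its normal orientation. Then $L$ is transverse to the vertical lines in the collar, over $P$, and over the sutures of $U$. Away from $N_S$, the segments into which $L$ cuts these lines are the $I$-fibres of the extension $U'$.

By induction, $U'$ has a foliation with sets $Z'_0\subset\dots\subset Z'_{n-1}$. Regluing along $L$ gives a foliation of $\widehat U$ that is transverse to the vertical lines far out in the collar. Add $R(U)\times\{\infty\}$ as a union of leaves.

Over any disc in $R(U)$, the leaves far out in the collar are graphs lying between consecutive sheets of $L$. So the result is a foliation. The manifold that it foliates is homeomorphic to $U$, by a map that respects the $I$-fibres.

Set $Z_0=R(U)\times\{\infty\}$. For $i\ge1$, let $Z_i$ be the union of $Z_0$ and the image of $Z'_{i-1}$. Properties (i)–(iv) follow. $\square$

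*Proof of Proposition 4.5.* Apply Lemma 8.1 to $U=N=M_S$, with $n=h(M_S)$, and reglue along $S$. By (iii), each leaf in $Z_i$ has depth at most $i$.

By (ii), the foliation on each torus of $\partial M$ is a suspension. So it has no Reeb annuli, and every leaf that meets $\partial M$ meets a closed transversal. By Goodman's theorem [6], a leaf that meets no closed transversal would therefore be a torus. By (iv), there is no such leaf. So the foliation is taut. $\square$

## 9. The order of growth

The linear dependence on $t$ in Theorem 1.4 cannot be improved. Let $K_n$ be the $n$-fold iterated untwisted double of the trefoil. Its exterior is made from the trefoil exterior and $n$ copies of the Whitehead link exterior, using a fixed gluing map. So it has an ideal triangulation with $O(n)$ tetrahedra. On the other hand, Cantwell and Conlon [3] showed that the depth of such iterated doubles grows at least linearly in $n$.

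These knots are satellites. We have not determined whether the linear rate in Theorem 1.1 is attained by hyperbolic knots, and we have made no attempt to optimise the constants. There is no inequality in the reverse direction, since fibred hyperbolic knots have depth zero and unbounded volume.
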